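# A finiteness principle for fixed points on CAT(0) complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a finitely generated group act on a CAT(0) complex with finitely many shapes of cells. We prove that the group fixes a point as soon as each word of length at most $N$ in the generators does, where $N$ depends only on the shapes. For such complexes this settles, in every dimension, the conjectures of Norin–Osajda–Przytycki on torsion groups and of Haettel–Osajda on locally elliptic actions. As an application, a finitely generated group acting properly on a finite dimensional CAT(0) cube complex is virtually abelian or has uniform exponential growth.

**Contents**

1. Introduction.
2. A Steiner-type point of a convex function.
3. Linear escape and the Closing Lemma.
4. Proof of the finiteness principle.
5. Cube complexes and uniform exponential growth.
6. Further results and comments.

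## 1. Introduction.

### 1.1. Main definitions and results.

Let $X$ be a simplicial complex, not necessarily locally finite, and let $d$ be a complete CAT(0) metric on $X$. Write $x_v$ for the barycentric coordinate of $x\in X$ at the vertex $v$. Given $\lambda\ge1$, we call $X$ a *$\lambda$-regular CAT(0) complex* if

- $|x_v-y_v|\le\lambda\, d(x,y)$ for all $x,y\in X$ and all vertices $v$;
- $d(x,y)\le\lambda\max_v|x_v-y_v|$ whenever $x,y$ lie in one simplex.

An *automorphism* of $X$ is a simplicial automorphism which preserves $d$. An isometry is *elliptic* if it has a fixed point. A *word of length $k$ in $S$* is a product of $k$ elements of $S\cup S^{-1}$.

A piecewise Euclidean or piecewise hyperbolic CAT(0) complex with finitely many isometry types of cells becomes $\lambda$-regular after two barycentric subdivisions. Here $\lambda$ depends only on these types, and cellular isometries become automorphisms. See [BH, Chapter I.7].

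We prove the following "Finiteness Principle for Fixed Points".

**Theorem 1.1.** *Given $n\in\mathbb N$ and $\lambda\ge1$, there is a number $N=N(n,\lambda)$ with the following property. Let $S$ be a finite set of automorphisms of a $\lambda$-regular CAT(0) complex of dimension at most $n$. Suppose that every word of length at most $N$ in $S$ is elliptic.*

*Then the group generated by $S$ fixes a point.*

**Corollary 1.2.** *Let a finitely generated group $\Gamma$ act by cellular isometries on a piecewise Euclidean or piecewise hyperbolic CAT(0) complex with finitely many shapes. If every element of $\Gamma$ is elliptic, in particular if $\Gamma$ is a torsion group, then $\Gamma$ fixes a point.*

Let us describe the background. For trees, Theorem 1.1 holds with $N=2$ by a lemma of Serre [Se]. For cube complexes, Corollary 1.2 goes back to Sageev [Sa]. Parreau [Pa] treated linear groups acting on Bruhat–Tits buildings.

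Norin, Osajda and Przytycki [NOP] proved the statement about torsion groups in dimension two and conjectured it in all dimensions. Haettel and Osajda [HO] conjectured that an action of a finitely generated group on a finite dimensional nonpositively curved complex has bounded orbits if every element does. They verified this for several classes of complexes. Corollary 1.2 confirms both conjectures for CAT(0) complexes, under the usual assumption of finitely many shapes.

The closest work on general CAT(0) spaces is Izeki's theorem on actions with vanishing rate of escape [Iz], together with the fixed point theorems for torsion groups of Izeki–Karlsson [IK] and Hou–Izeki–Ji–Karlsson–Wu [HIJKW]. Theorem 1.1 makes no assumption on the orders of elements, and it tests only words of bounded length.

The bound on the length leads to the next result.

**Theorem 1.3.** *Given $n\in\mathbb N$, there is a number $N'=N'(n)$ with the following property. Let a group $\Gamma$, generated by a finite set $S$, act on a CAT(0) cube complex of dimension at most $n$. Then at least one of the following holds:*

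*(i) two words of length at most $N'$ in $S$ freely generate a free semigroup;*

*(ii) a finite index subgroup of $\Gamma$ has a homomorphism to $\mathbb Z^n$ whose kernel fixes a point.*

*In particular, if vertex stabilizers are finite, then $\Gamma$ is virtually abelian or its growth rate with respect to $S$ is at least $2^{1/N'}$.*

Kar and Sageev [KS] proved uniform exponential growth for free actions in dimension two and raised the problem in higher dimensions. Gupta, Jankiewicz and Ng [GJN] treated arbitrary actions in dimension two, and free actions on cocompact complexes with isolated flats.

### 1.2. Main ideas of the proof.

A *Hadamard space* is a complete CAT(0) space. Its *dimension* is the supremum of the covering dimensions of its compact subsets [Kl]. We call an isometry $g$ of a Hadamard space $Y$ *$C$-elliptic* if it is elliptic and
$$\operatorname{dist}(y,\operatorname{Fix}g)\le C\,d(y,gy)\quad\text{for all }y\in Y.$$
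Elliptic automorphisms of a $\lambda$-regular complex are $C$-elliptic with $C=C(n,\lambda)$; see Lemma 4.1. Thus Theorem 1.1 reduces to a statement which does not mention cells.

**Theorem 1.4.** *Given $n\in\mathbb N$ and $C\ge1$, there is a number $N$ such that a finite set $S$ of isometries of a Hadamard space of dimension at most $n$ has a common fixed point, provided every word of length at most $N$ in $S$ is $C$-elliptic.*

Our method comes from the work of Fefferman and Shvartsman on Lipschitz selections [FS]. They first construct a family of convex sets which is Lipschitz in the Hausdorff distance. They then pass from sets to points by Shvartsman's Steiner-type point [Sh]. We follow the same two steps. A slowly growing orbit gives an almost invariant convex function, and a Steiner-type point turns this function into an almost fixed point.

Let $\mathcal C(Y)$ be the family of convex $1$-Lipschitz functions $\varphi$ on $Y$ such that $\varphi-d(o,\cdot)$ is bounded below. The choice of $o\in Y$ does not matter.

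**Theorem 1.5.** *Let $Y$ be a Hadamard space of dimension at most $n$. There is a mapping $\operatorname{St}:\mathcal C(Y)\to Y$ such that*

*(i) $\operatorname{St}(\varphi\circ g^{-1})=g\operatorname{St}(\varphi)$ for every isometry $g$ of $Y$;*

*(ii) $d(\operatorname{St}(\varphi),\operatorname{St}(\psi))\le\gamma\sup_Y|\varphi-\psi|$, where $\gamma$ depends only on $n$.*

Lipschitz centers for special classes of Hadamard spaces appear in [LPS]. The construction in [Sh] uses Lebesgue measure, which is not available here. We adapt instead the induction on labels from [FS, Sections 3–4], in which each step either solves the problem or adds a new vector to a basis. Each step of our construction either produces a conical minimum or adds a direction almost orthogonal to the earlier ones. The dimension bounds the number of steps.

For a finite set $S$ of isometries put
$$L(S,y)=\max_{s\in S}d(y,sy),\qquad L(S)=\inf_{y\in Y}L(S,y).$$

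**Theorem 1.6.** *Let $S=S^{-1}$ be a finite set of isometries, containing the identity, of a Hadamard space of dimension at most $n$. Then $L(S^k)\ge k\,L(S)/\gamma$ for every $k\in\mathbb N$.*

Without a bound on the dimension, the best general lower bound has order $\sqrt k\,L(S)$; see Breuillard and Fujiwara [BF].

Finally, a recurrence argument converts linear growth of an orbit into a single element whose first several powers move a point almost along a straight line. Such an element cannot be $C$-elliptic.

## 2. A Steiner-type point of a convex function.

### 2.1. Hadamard spaces of finite dimension.

Write $(1-s)p+sq$ for the point of the segment $[p,q]$ at distance $s\,d(p,q)$ from $p$. For this point $z$ and every $w\in Y$,
$$d(w,z)^2\le(1-s)\,d(w,p)^2+s\,d(w,q)^2-s(1-s)\,d(p,q)^2.\tag{2.1}$$
The metric of $Y$ is convex. A decreasing sequence of nonempty bounded closed convex sets has nonempty intersection. Hence a continuous convex function which tends to $+\infty$ at infinity attains its minimum.

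The dimension enters through two known results.

**Theorem 2.1.** ([CL, Theorem 1.3 and Lemma 2.2]) *Let $Y$ be a Hadamard space of dimension at most $n$.*

*(a) (Jung) The circumradius of every finite set $B\subset Y$ satisfies*
$$(\operatorname{rad}B)^2\le\frac{n}{2(n+1)}\,(\operatorname{diam}B)^2.\tag{2.2}$$

*(b) (Helly) A finite family of closed convex sets has a common point if every subfamily with at most $n+1$ members does.*

In [CL], part (b) is stated for open sets. To obtain the closed case, intersect the sets with a large ball, apply the open case to their $\varepsilon$-neighborhoods, and let $\varepsilon\to0$.

The proofs of Theorems 1.5 and 1.6 use the dimension only through (2.2).

### 2.2. Basic Convex Functions. Statement of the Main Lemma.

Put
$$M=n+2,\qquad\eta=\frac1{4M^3},\qquad A=\frac{2M}{\eta^2}.$$
Given $\varphi\in\mathcal C(Y)$, set $F_0=\Phi_0=\varphi$. For $j=1,\dots,M$ define
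$$F_j(y)=\sup_{a\in Y}\,\{d(y,a)-A\Phi_{j-1}(a)\},\qquad\Phi_j=\Phi_{j-1}+F_j.\tag{2.3}$$
The transform in (2.3) is the one which underlies Isbell's injective hull [Is]. By induction, each $F_j$ is finite and belongs to $\mathcal C(Y)$.

We call $x$ a *sharp minimum* of a function $\Phi$ if
$$A\,(\Phi(y)-\Phi(x))\ge d(x,y)\quad\text{for all }y\in Y.$$
If $x$ is a sharp minimum of $\Phi_{j-1}$, the triangle inequality gives $F_j=d(\cdot,x)-A\Phi_{j-1}(x)$. Therefore $x$ is also a sharp minimum of $\Phi_j,\dots,\Phi_M$.

**Main Lemma 2.2.** *If $Y$ satisfies (2.2), then $\Phi_M$ has a sharp minimum.*

### 2.3. Slopes.

We say that $G$ has *slope at most $\sigma$ at $x$* if $G(y)\ge G(x)-\sigma\,d(x,y)$ for all $y$.

**Lemma 2.3.** *Let $G=\Phi_{j-1}$ and $F=F_j$. If $F+G$ has slope at most $\sigma$ at $x$, then both $F$ and $G$ have slope at most $(\sigma^2+2/A)^{1/2}$ at $x$.*

*Proof.* Fix $p\in Y$ and $s>0$. Let $z$ minimize $G+d(p,\cdot)^2/(2s)$. Comparing $z$ with nearby points of $[z,a]$ and using (2.1), we get
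$$d(z,a)^2+d(p,z)^2\le d(p,a)^2+2s\,(G(a)-G(z))\quad\text{for all }a\in Y.\tag{2.4}$$
We claim that
$$F(z)\le F(p)+s/A.\tag{2.5}$$
In the supremum defining $F(z)$, it suffices to consider points $a$ which do at least as well as $a=z$. These satisfy $G(a)-G(z)\le d(z,a)/A$. Put $e=d(z,a)-d(p,a)$, so that $|e|\le d(p,z)$. Then (2.4) yields
$$2e\,d(z,a)\le e^2-d(p,z)^2+2s\,d(z,a)/A\le2s\,d(z,a)/A.$$
Thus $e\le s/A$ if $a\ne z$, while $e\le0$ if $a=z$. This proves (2.5).

Now let $q\in Y$, and suppose that $x\in\{p,q\}$. By (2.5), and by (2.4) with $a=q$,
$$\begin{aligned}F(x)+G(x)&\le F(z)+G(z)+\sigma\,d(x,z)\\&\le F(p)+G(q)+\frac sA+\frac{d(p,q)^2-d(x,z)^2}{2s}+\sigma\,d(x,z)\\&\le F(p)+G(q)+\frac{d(p,q)^2}{2s}+\frac s2\Big(\sigma^2+\frac2A\Big).\end{aligned}$$
Taking the infimum over $s$, we obtain
$$F(x)+G(x)\le F(p)+G(q)+(\sigma^2+2/A)^{1/2}\,d(p,q).$$
The choices $q=x$ and $p=x$ give the two assertions. $\square$

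Until the end of the proof of the Main Lemma, let $x$ be a minimum point of $\Phi_M$. Apply Lemma 2.3 for $j=M,\dots,1$, starting with $\sigma=0$. Since $2M/A=\eta^2$, we conclude that
$$F_j(y)\ge F_j(x)-\eta\,d(x,y)\quad\text{for all }y\in Y,\ 0\le j\le M.\tag{2.6}$$

### 2.4. Adding a direction.

Suppose that the Main Lemma fails. Then $x$ is not a sharp minimum of any $\Phi_{j-1}$, which means that
$$\rho=\min_{1\le j\le M}\{F_j(x)+A\Phi_{j-1}(x)\}>0.$$
We work at the lengthscale $t=\rho/(2+2AM)$.

**Lemma 2.4.** ("Adding a Direction") *Let $1\le j\le M$, and let $d(x,m)\le\eta t$. There is a point $y$ with $d(x,y)=t$ such that*

*(a) $\Phi_{j-1}(y)\le\Phi_{j-1}(x)+t/A$;*

*(b) $d(m,y)\ge(1-2\eta^2)\,t$;*

*(c) $d(w,y)^2\le d(w,x)^2+t^2+2t\,(F_j(w)-F_j(x)+3\eta t)$ for all $w\in Y$.*

*Proof.* Choose $a$ with
$$d(m,a)-A\Phi_{j-1}(a)\ge F_j(m)-\eta^2t.\tag{2.7}$$
Since $F_j$ is $1$-Lipschitz,
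$$d(x,a)-A\Phi_{j-1}(a)\ge F_j(x)-3\eta t.\tag{2.8}$$
With $D=d(x,a)$, it follows that
$$D-A\,(\Phi_{j-1}(a)-\Phi_{j-1}(x))\ge\rho-3\eta t\ge\rho/2.$$
Hence $\Phi_{j-1}(a)\le\Phi_{j-1}(x)+D/A$. Also $D\ge t$, because $\Phi_{j-1}$ is $M$-Lipschitz. Let $y\in[x,a]$ be at distance $t$ from $x$. Then (a) follows by convexity.

By (2.7), (2.3) and (2.6),
$$d(m,y)-t\ge d(m,a)-D\ge F_j(m)-\eta^2t-F_j(x)\ge-2\eta^2t,$$
which is (b).

Put $e=d(w,a)-D$, so that $|e|\le d(w,x)$. Inequality (2.1) gives
$$d(w,y)^2\le d(w,x)^2+t^2+2te+\frac tD\,(e^2-d(w,x)^2)\le d(w,x)^2+t^2+2te.$$
By (2.3) and (2.8), $e\le F_j(w)-F_j(x)+3\eta t$. This proves (c). $\square$

### 2.5. Proof of the Main Lemma: the final step.

We construct a set which violates (2.2), using inductive means as in [St]. Put $P=M/\eta$ and $m_0=x$. For $j=1,\dots,M$, let $y_j$ be given by Lemma 2.4 with $m=m_{j-1}$, and set
$$m_j=\Big(1-\frac1{P+j}\Big)m_{j-1}+\frac1{P+j}\,y_j.$$
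By convexity, $d(x,m_j)\le jt/(P+j)\le\eta t$, so the construction can be continued. Let $B=\{y_1,\dots,y_M\}$.

*The diameter of $B$.* Let $1\le i<j$. Recall that $\Phi_{j-1}=F_0+\dots+F_{j-1}$. Property (a), together with (2.6) for the summands other than $F_i$, shows that
$$F_i(y_j)-F_i(x)\le t/A+(j-1)\eta t\le M\eta t.$$
Property (c) of $y_i$, with $w=y_j$, now gives
$$(\operatorname{diam}B)^2\le2t^2\,(1+(M+3)\eta).\tag{2.9}$$

*The circumradius of $B$.* For every $c\in Y$, (2.1) and (b) imply
$$(P+j-1)\,d(c,m_{j-1})^2+d(c,y_j)^2\ge(P+j)\,d(c,m_j)^2+(1-1/P-4\eta^2)\,t^2.$$
Summing over $j$, we get
$$P\,d(c,x)^2+\sum_{j=1}^Md(c,y_j)^2\ge M\,(1-1/P-4\eta^2)\,t^2.\tag{2.10}$$
Let $c_0$ and $R$ be the circumcenter and circumradius of $B$. Take $c=(1-s)x+sc_0$ with $s=\eta/(1+\eta)$, so that $Ps=M(1-s)$. When we bound the left side of (2.10) by (2.1), the terms containing $d(x,c_0)^2$ cancel. What remains is $M((1-s)t^2+sR^2)$. Hence
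$$1-R^2/t^2\le(1+\eta)(1/M+4\eta)\le1/M+5\eta.$$

On the other hand, (2.2) and (2.9) give
$$R^2/t^2\le1-\frac1{M-1}+(M+3)\eta.$$
Since $M\ge3$, these two inequalities imply
$$\frac1{M(M-1)}\le(M+8)\eta\le\frac1{M^2}.$$
This contradiction proves the Main Lemma. $\square$

*Proof of Theorem 1.5.* Define $\operatorname{St}(\varphi)$ to be the sharp minimum of $\Phi_M$. It is unique, and (2.3) involves only the metric, so (i) holds.

Let $\Psi_j$ be the functions constructed from $\psi$. By (2.3),
$$\sup|\Phi_M-\Psi_M|\le(1+A)^M\sup|\varphi-\psi|.$$
For $x=\operatorname{St}(\varphi)$ and $x'=\operatorname{St}(\psi)$ we have
$$2\,d(x,x')\le A\,\big(\Phi_M(x')-\Phi_M(x)+\Psi_M(x)-\Psi_M(x')\big)\le2A\sup|\Phi_M-\Psi_M|.$$
Thus (ii) holds with $\gamma=A(1+A)^M$. $\square$

## 3. Linear escape and the Closing Lemma.

### 3.1. Proof of Theorem 1.6.

Fix $y\in Y$ and put $R=L(S^k,y)$. Let $|g|$ denote word length in the group $\Gamma$ generated by $S$. Cutting a word into pieces of length at most $k$, we see that $d(y,gy)\le R\,(|g|/k+1)$. Therefore the function
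$$\varphi(w)=\sup_{g\in\Gamma}\,\{d(w,gy)-R\,|g|/k\}$$
satisfies $d(w,y)\le\varphi(w)\le d(w,y)+R$. It belongs to $\mathcal C(Y)$.

For $s\in S$, the numbers $|sg|$ and $|g|$ differ by at most $1$. Hence $|\varphi\circ s^{-1}-\varphi|\le R/k$. By Theorem 1.5, the point $x=\operatorname{St}(\varphi)$ satisfies $d(x,sx)\le\gamma R/k$ for all $s\in S$. Taking the infimum over $y$ completes the proof. $\square$

### 3.2. The Closing Lemma.

In this subsection $Y$ is an arbitrary Hadamard space and $o\in Y$. We need the following case of a theorem of Karlsson and Margulis.

**Theorem 3.1.** ([KM, Theorem 2.1]) *Let $T$ be an ergodic measure preserving transformation of a probability space $\Omega$. Let $w$ be a measurable map from $\Omega$ to a finite set of isometries of $Y$, and put*
$$p_k(\omega)=w(\omega)w(T\omega)\cdots w(T^{k-1}\omega)\,o.$$
*Then $d(o,p_k)/k$ converges almost everywhere to a constant $\ell$. If $\ell>0$, then for almost every $\omega$ there is a unit speed geodesic ray $\xi$ from $o$ with $d(p_k(\omega),\xi(\ell k))/k\to0$.*

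The use of recurrence below is related to Swenson's construction of elements of infinite order [Sw] and to Morris's ergodic approach to the joint spectral radius [Mo]. No local compactness of $Y$ is needed.

**Closing Lemma 3.2.** *Let $S$ be a finite set of isometries of $Y$. Suppose that $L(S^k,o)\ge ck$ for some $c>0$ and all $k$. Then for every integer $K\ge2$ there is a word $g$ in $S$ with*
$$d(o,g^Ko)\ge(K-1)\,d(o,go)>0.$$

*Proof.* Let $\Omega=S^{\mathbb Z}$, with the left shift $T$. Define $g_k(\omega)$, $k\in\mathbb Z$, by $g_0=1$ and $g_{k+1}(\omega)=g_k(\omega)\,\omega_k$. Put $p_k=g_ko$ and $a_k=d(o,p_k)$. Then
$$d(p_i(\omega),p_{i+k}(\omega))=a_k(T^i\omega),\qquad g_{-k}(T^k\omega)=g_k(\omega)^{-1}.\tag{3.1}$$

*Step 1. An invariant measure with positive drift.* For each $J$, choose a $J$-periodic $\omega$ with $a_J(\omega)\ge cJ$. Let $\mu_J=\frac1J\sum_{i=0}^{J-1}\delta_{T^i\omega}$.

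Fix $k\le J/2$. For each residue $r$ modulo $k$, the triangle inequality gives
$$cJ\le2k\,L(S,o)+\sum_{0\le i\le J-k,\ i\equiv r}a_k(T^i\omega).$$
Summing over $r$, we get $\int a_k\,d\mu_J\ge ck-2k^2L(S,o)/J$. Thus a weak limit point $\mu$ of the $\mu_J$ is invariant and satisfies $\int a_k\,d\mu\ge ck$ for all $k$.

By Kingman's theorem, $a_k/k$ converges almost everywhere, and its limit has integral at least $c$. Replace $\mu$ by an ergodic component on which this limit is a constant $\ell>0$.

*Step 2. Two opposite rays.* By (3.1), $a_{-k}$ and $a_k$ have the same distribution. Applying Theorem 3.1 to $T$ and to $T^{-1}$, we obtain for almost every $\omega$ rays $\xi^\pm$ from $o$ such that
$$d(p_{\pm k},\xi^\pm(\ell k))/k\to0.\tag{3.2}$$
By convexity, $d(\xi^-(R),\xi^+(R))/R$ is nondecreasing in $R$. By (3.2), its limit equals $\lim d(p_{-k},p_k)/(\ell k)$. But $d(p_{-k},p_k)$ has the same distribution as $a_{2k}$. Therefore
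$$\lim_{R\to\infty}d(\xi^-(R),\xi^+(R))/R=2\quad\text{almost everywhere}.\tag{3.3}$$

*Step 3. Recurrence.* Put $\varepsilon=K^{-4}$. For $m,R\in\mathbb N$, let $q^\pm_{m,R}(\omega)$ be the point of $[o,p_{\pm m}(\omega)]$ at distance $R$ from $o$, when it exists. All these points together form a *countable* set $Q$. By (3.2) and convexity, $q^\pm_{m,R}\to\xi^\pm(R)$ as $m\to\infty$.

Hence, by (3.3), for almost every $\omega$ there are $R,m_0\in\mathbb N$ and $z^\pm\in Q$ such that
$$d(z^-,z^+)\ge(2-\varepsilon/2)R,\qquad d(q^\pm_{m,R}(\omega),z^\pm)\le\varepsilon R/4\quad\text{for all }m\ge m_0.\tag{3.4}$$
There are only countably many choices of $R,m_0,z^\pm$. So one choice satisfies (3.4) for all $\omega$ in a set $E$ of positive measure. The Poincaré recurrence theorem gives $\omega\in E$ and $m\ge m_0$ with $T^m\omega\in E$.

Let $g=g_m(\omega)$ and $D=d(o,go)\ge R$. By (3.1), $go=p_m(\omega)$ and $g^{-1}o=p_{-m}(T^m\omega)$. By (3.4), the points of $[o,go]$ and $[o,g^{-1}o]$ at distance $R$ from $o$ are at least $(2-\varepsilon)R$ apart. Convexity gives
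$$d(g^{-1}o,go)\ge(2-\varepsilon)D.\tag{3.5}$$

*Step 4. Powers of $g$.* By (2.1) and (3.5), $g^jo$ lies within $\sqrt\varepsilon D$ of the midpoint of $[g^{j-1}o,g^{j+1}o]$. Thus the numbers $f_j=d(o,g^jo)$ satisfy
$$f_{j+1}-f_j\ge f_j-f_{j-1}-2\sqrt\varepsilon D.$$
Since $f_0=0$ and $f_1=D$, we obtain $f_K\ge KD-K^2\sqrt\varepsilon D=(K-1)D$. $\square$

## 4. Proof of the finiteness principle.

### 4.1. Hadamard spaces: proof of Theorem 1.4.

Suppose that the theorem fails for some $n$ and $C$. Then for each $i$ there is a finite set $S_i$ of isometries of a Hadamard space $Y_i$, of dimension at most $n$, with two properties. All words of length at most $i$ in $S_i$ are $C$-elliptic, and $S_i$ has no common fixed point.

By Theorem 2.1(b), some elements $s_{i,0},\dots,s_{i,n}\in S_i$, not necessarily distinct, already have no common fixed point. Put $f_i(y)=\max_jd(y,s_{i,j}y)>0$.

There is a point $o_i\in Y_i$ such that
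$$f_i(y)\ge f_i(o_i)/2\quad\text{whenever }d(y,o_i)\le i\,f_i(o_i).\tag{4.1}$$
Otherwise we could halve $f_i$ repeatedly along a Cauchy sequence, and $f_i$ would vanish at its limit. Rescale $Y_i$ so that $f_i(o_i)=1$. This does not affect $C$-ellipticity.

Let $(Y,o)$ be an ultralimit of $(Y_i,o_i)$ along a nonprincipal ultrafilter. It is a Hadamard space [BH, II.3.10]. It satisfies (2.2), since we may take ultralimits of circumcenters of finite sets.

The sequences $(s_{i,j})_i$ define isometries $s_j$ of $Y$. Let $S=\{1,s_0^{\pm1},\dots,s_n^{\pm1}\}$. By (4.1), $L(S)\ge1/2$. Theorem 1.6, whose proof used only (2.2), gives $L(S^k,o)\ge k/(2\gamma)$ for all $k$.

A $C$-elliptic isometry $g$ satisfies
$$d(y,g^Ky)\le2\operatorname{dist}(y,\operatorname{Fix}g)\le2C\,d(y,gy).$$
Any fixed word is $C$-elliptic in $Y_i$ for all large $i$. Hence $d(o,g^Ko)\le2C\,d(o,go)$ for every word $g$ in $S$ and every $K$. For $K>2C+1$, this contradicts the Closing Lemma. $\square$

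### 4.2. Complexes: proof of Theorem 1.1.

**Lemma 4.1.** *Every elliptic automorphism $g$ of a $\lambda$-regular CAT(0) complex of dimension at most $n$ is $C$-elliptic with $C=\lambda^2(n+1)^2$.*

*Proof.* Let $x\notin\operatorname{Fix}g$, and let $p$ be the nearest fixed point. Choose $y\in[p,x]$, $y\ne p$, so close to $p$ that
$$\delta=\lambda\,d(y,gy)<(n+1)^{-2}.$$
Since $(gy)_{gv}=y_v$, we have $|y_{gv}-y_v|\le\delta$ for every vertex $v$.

The set consisting of $0$ and the numbers $y_v$ has at most $n+2$ elements. Split it into blocks at the gaps of length greater than $\delta$. Let $y'_v$ be the least element of the block containing $y_v$. Then
$$y'_{gv}=y'_v,\qquad0\le y'_v\le y_v\le y'_v+(n+1)\delta.$$
In particular, $\sigma=\sum_vy'_v\ge1-(n+1)^2\delta>0$.

The point $z$ with coordinates $y'_v/\sigma$ is fixed by $g$ and lies in a simplex containing $y$. Both $z_v-y'_v$ and $y_v-y'_v$ belong to $[0,1-\sigma]$. Consequently,
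$$d(y,p)=\operatorname{dist}(y,\operatorname{Fix}g)\le d(y,z)\le\lambda(1-\sigma)\le C\,d(y,gy).$$
By convexity, $d(y,gy)/d(y,p)\le d(x,gx)/d(x,p)$. Hence $d(x,p)\le C\,d(x,gx)$. $\square$

*Proof of Theorem 1.1.* The barycentric coordinates are continuous, so a compact subset of $X$, being separable, lies in a countable subcomplex. By the countable sum theorem, its covering dimension is at most $n$. Thus $X$ is a Hadamard space of dimension at most $n$. Apply Lemma 4.1 and Theorem 1.4. $\square$

Corollary 1.2 follows. For its last assertion, note that an element of finite order fixes the circumcenter of any of its orbits.

## 5. Cube complexes and uniform exponential growth.

In this section we prove Theorem 1.3. Let $N$ be the number given by Theorem 1.1 for cube complexes of dimension at most $n$. Put
$$r=N+2n+2,\qquad N'=8n^3r.$$
We assume throughout that alternative (i) fails.

### 5.1. Halfspaces and directions.

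We regard halfspaces as sets of vertices, and write $h^*$ for the complement of $h$. After a cubical subdivision we may assume that $gh\ne h^*$ for all $g$ and $h$.

Halfspaces $h,k$ are *transverse* if each of $h,h^*$ meets each of $k,k^*$. Otherwise they are nested (possibly equal), or disjoint, or have disjoint complements. At most $n$ halfspaces are pairwise transverse. Only finitely many halfspaces separate two given vertices.

By Haglund's theorem [Ha], each $g$ either fixes a vertex or translates along a combinatorial geodesic, called an axis.

Let $H(g)$ be the set of halfspaces $h$ with $g^mh\subsetneq h$ for some $m\ge1$. We record three properties of this set.

**(H1)** *If $h\in H(g)$ and $x$ is a vertex, then $g^jx\in h$ and $g^{-j}x\notin h$ for all large $j$.*

Indeed, the chain $g^{jm}h$, $j\in\mathbb Z$, has empty intersection and covers all vertices. Otherwise infinitely many halfspaces would separate two vertices. It follows that any two members of $H(g)$ are nested or transverse. Applying this to $h,gh,\dots,g^nh$, we see that one can take $m\le n$.

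**(H2)** *If $h\in H(g)$ and $g^mk=k$ for some $m\ge1$, then $k$ is transverse to $h$.*

This follows from (H1), applied to vertices of $k$ and of $k^*$.

**(H3)** *Suppose that $k$ is nested with some $h\in H(g)$, and also with $g^mk$ for some $m\ge1$. Then $k\in H(g)$.*

Indeed, $g^mk\ne k$ by (H2), and $k\notin H(g^{-1})$ by (H1).

A *direction* of $g$ is a connected component of $H(g)$, where two halfspaces are joined if they are nested. If $\mathcal D$ is a direction of $g$, then $\mathcal D^*=\{h^*:h\in\mathcal D\}$ is a direction of $g^{-1}$. If $gh\subsetneq h$, then $g$ preserves its direction containing $h$.

**Lemma 5.1.** *Let $t,u$ be words of length at most $4nr$. A direction of $t$ and a direction of $u$ are equal or have no halfspace in common.*

*Proof.* We begin with a version of the "all or nothing" argument of [KS] and [Ja]. Let $\tau=t^m$ with $1\le m\le n^2$. We claim that
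$$\tau h\subsetneq h\ \text{ and }\ h\in H(u)\quad\Longrightarrow\quad\tau^jh\in H(u)\ \text{ for all }j\in\mathbb Z.\tag{5.1}$$
Choose $m_1\le n$ with $u^{m_1}h\subsetneq h$. Then choose $1\le m_2\le n$ so that, for $v=u^{m_1m_2}$, the halfspaces $\tau h$ and $v\tau h$ are not transverse. Both lie in $h$.

If they were disjoint, then $\tau$ and $v\tau$ would freely generate a free semigroup by ping-pong. Their lengths are at most $2n^2\cdot4nr=N'$, so this is excluded. Hence they are nested, and $\tau h\in H(u)$ by (H3). Iterating, and arguing likewise with $\tau^{-1},u^{-1},h^*$, we obtain (5.1).

Now let $h,k\in H(t)$ be nested, with $h\in H(u)$. We show that $k\in H(u)$. Passing to complements and inverses if necessary, assume that $k\subset h$. Choose $m\le n^2$ such that $\tau=t^m$ maps both $h$ and $k$ strictly into themselves.

Fix a vertex $x$. For large $j$, the halfspace $k'=\tau^{-j}k$ contains $x,u^{-1}x,\dots,u^{-n}x$. So the halfspaces $k',uk',\dots,u^nk'$ have a common vertex. By (5.1), $k'\subset\tau^{-j}h\in H(u)$, so by (H1) their complements also have a common vertex. Two of them are therefore nested. Then $k'\in H(u)$ by (H3), and $k\in H(u)$ by (5.1).

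Thus a direction of $t$ which meets $H(u)$ lies in a direction of $u$. Interchanging $t$ and $u$ completes the proof. $\square$

**Lemma 5.2.** *Let $\mathcal D,\mathcal E$ be directions of words $t,u$ of length at most $r$. If $\mathcal E\ne\mathcal D,\mathcal D^*$, then every member of $\mathcal D$ is transverse to every member of $\mathcal E$.*

*Proof.* If $\mathcal D$ meets $H(u)\cup H(u^{-1})$, then $\mathcal D$ or $\mathcal D^*$ is a direction of $u$ by Lemma 5.1. Distinct directions of $u$ are transverse by (H1), so the lemma holds in this case.

Assume now that $\mathcal D$ does not meet this union. It suffices to find $q\ge1$ with $u^q\mathcal D=\mathcal D$. Indeed, for $k\in\mathcal D$, two of the halfspaces $u^{qi}k$ are then nested. By our assumption they are equal, and (H2) applies.

Choose $h\in\mathcal D$ and $\tau=t^m$, $m\le n$, with $\tau h\subsetneq h$. Put $h_j=\tau^jh$. Suppose that $u^ih_j=h_j$ for some $j$ and some $1\le i\le n$. Then $u^i\mathcal D=\mathcal D$ by Lemma 5.1, applied to $t$ and $u^itu^{-i}$.

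Otherwise each $j$ has at least one of the following properties:

(a) $u^ih_j^*\cap h_j^*=\emptyset$ for some $1\le i\le n$;

(b) $u^ih_j\cap h_j=\emptyset$ for some $1\le i\le n$.

By (H1), property (a) fails for all large positive $j$, and (b) fails for all large negative $j$. So there is an index $j$ with property (a) such that $j+1$ has property (b).

Put $k=h_j$. We have found $a,b\in\{u,\dots,u^n\}$ such that
$$a^{\pm1}k^*\subset k,\qquad ck\subsetneq k^*,\quad\text{where }c=\tau^{-1}b\tau.$$
Hence both words $ca^{\pm1}$ map $k^*$ strictly into itself. Their lengths are at most $4nr$, so by Lemma 5.1 both preserve $\mathcal D^*$. Therefore $a^2=(ca^{-1})^{-1}(ca)$ preserves $\mathcal D$. $\square$

### 5.2. Proof of Theorem 1.3.

Let $\mathfrak D_l$ be the set of directions of words of length at most $l$. By Lemma 5.2, $\mathfrak D_r$ consists of at most $n$ pairs $\{\mathcal D,\mathcal D^*\}$. Hence $\mathfrak D_l=\mathfrak D_{l+2}$ for some $l\in\{N,N+2,\dots,N+2n\}$. Since $s^{\pm1}\mathfrak D_l\subset\mathfrak D_{l+2}$ for $s\in S$, the finite set $\mathfrak D=\mathfrak D_l$ is $\Gamma$-invariant. Fix a vertex $x$.

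*Halfspaces outside $\bigcup\mathfrak D$.* These are the halfspaces of a CAT(0) cube complex $X'$ of dimension at most $n$ on which $\Gamma$ acts, the restriction quotient [CS, Section 2.3].

A word $g$ of length at most $N$ has $H(g)=\emptyset$ in $X'$. So it has no axis there: among the translates of a halfspace entered by an axis, two are strictly nested. By Haglund's theorem and Theorem 1.1, $\Gamma$ fixes a point of $X'$. Consequently,
$$\sup_{g\in\Gamma}\ \#\Big\{h\notin\bigcup\mathfrak D:\ h\text{ separates }x\text{ from }gx\Big\}<\infty.\tag{5.2}$$

*Halfspaces in $\bigcup\mathfrak D$.* Let $\Gamma_0$ be the kernel of the action of $\Gamma$ on $\mathfrak D$. For $\mathcal D\in\mathfrak D$ put
$$\chi_{\mathcal D}(g)=\sum_{h\in\mathcal D}\big(\mathbf 1_h(gx)-\mathbf 1_h(x)\big),\qquad g\in\Gamma_0.$$
This is a homomorphism to $\mathbb Z$, independent of $x$, and $\chi_{\mathcal D^*}=-\chi_{\mathcal D}$. Let $K$ be the intersection of the kernels. It is the kernel of a homomorphism $\Gamma_0\to\mathbb Z^n$.

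Suppose that $g\in\Gamma_0$ and $gh\subsetneq h$ for some $h\in\mathcal D$. Every $k\in\mathcal D$ is nested with some $g^mk$, $m\ge1$, because these translates lie in $\mathcal D$. By (H3) and connectedness, $\mathcal D\subset H(g)$. Computing $\chi_{\mathcal D}(g)$ on an axis of $g$, we find that $\chi_{\mathcal D}(g)>0$.

It follows that every $K$-orbit in $\mathcal D$ consists of pairwise transverse halfspaces. In particular, it is finite.

Let $\mathcal D$ be a direction of $t$, and let $\tau\in\Gamma_0$ be a positive power of $t$. An axis of $\tau$ enters every member of $\mathcal D$, so $\mathcal D$ consists of finitely many $\langle\tau\rangle$-orbits.

For $h\in\mathcal D$ we have $K\tau^jh=\tau^jKh$. By (H1), for large $|j|$ the vertex $x$ lies in all members of this finite set, or in none. Thus only finitely many members of $\mathcal D$ separate points of $Kx$.

Together with (5.2), this shows that $Kx$ is bounded. So $K$ fixes a point, which proves (ii).

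If vertex stabilizers are finite, then $K$ is finite, since it preserves a cube. A finitely generated finite-by-abelian group is virtually abelian. In case (i), the ball of radius $jN'$ in $\Gamma$ has at least $2^j$ elements. This gives the last assertion of the theorem. $\square$

## 6. Further results and comments.

**• The finiteness number.** Let $S$ consist of the $n+1$ standard reflections of the affine Coxeter group $\widetilde C_n$, acting on the cubulated space $\mathbb R^n$. A word of length at most $n$ omits a generator, and so lies in a finite subgroup. The whole group has no fixed point. Hence $N\ge n+1$, even for cube complexes.

The constant $\gamma$ in Theorems 1.5 and 1.6 is explicit. The argument of Section 4.1, however, gives no explicit upper bound for $N$.

**• The role of $C$.** In Theorem 1.4, "$C$-elliptic" cannot be replaced by "elliptic". There are finitely generated groups of Euclidean isometries with no fixed point, all of whose elements are elliptic; see [BF]. We make no assertion about complexes whose cells degenerate.

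**• Words of bounded order.** An isometry of order at most $e$ is $e$-elliptic, as one sees by taking circumcenters of its orbits. Thus a finite set of isometries of a Hadamard space of dimension at most $n$ has a common fixed point if all words up to a length depending only on $n$ and $e$ have order at most $e$. We claim no priority for the special case of groups of bounded exponent; compare [HIJKW].
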